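# Complete binding of two interacting particles in the critical Harper model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Numerical work has shown that an on-site interaction extracts a sparse family of localized pairs from the multifractal spectrum of two particles in the Harper model. We prove that the interaction in fact removes every symmetric state from that spectrum. For almost every interaction strength, however small, the noninteracting spectrum carries no spectral weight and the two particles remain bound for all time. This holds for almost every flux and for every flux of bounded type, including the golden mean. If the strength varies randomly from site to site, with zero in its support, the whole symmetric sector is pure point with exponentially localized eigenstates.

---

The Harper model describes an electron on a square lattice in a magnetic field. At irrational flux and self-dual coupling its spectrum is a Cantor set of zero measure. Barelli, Bellissard, Jacquod and Shepelyansky [1], following [2], studied two particles in this model with an on-site interaction $U$. They found that a sparse, shifted copy of the butterfly detaches from the free spectrum and consists of localized pairs. They interpreted the dense, unshifted part as two particles spreading almost independently.

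Later numerical studies examined the localization of such pair states [3–5]. The theorem of Bourgain and Kachkovskiy [6] concerns a large potential, where each particle is localized already without interaction. A random on-site interaction without any potential was studied in [7]. Here we treat the critical point, with no perturbative assumption, and show that the states created by the interaction are complete.

The model is

$$
(H\varphi)_{n_1,n_2}=\sum_{\pm}(\varphi_{n_1\pm1,n_2}+\varphi_{n_1,n_2\pm1})+\Big(\sum_{i=1,2}2\cos(2\pi\alpha n_i+\beta)+U\delta_{n_1,n_2}\Big)\varphi_{n_1,n_2}. \tag{1}
$$

As in [1], it acts on symmetric functions in $\ell^2(\mathbb Z^2)$, since antisymmetric ones do not feel $U$. Write $H=H_0+UP$, where $P$ projects on the diagonal sites $|n,n\rangle$. Let $\Sigma$ be the one-particle spectrum. The spectrum of $H_0$ is $S=\Sigma+\Sigma$, the unshifted butterfly, and $S_\delta$ denotes its $\delta$-neighbourhood. Let $F_R$ project on $|n_1-n_2|>R$. We assume that $\alpha$ is irrational and satisfies:

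**(R)** For some $A$, the continued fraction of $\alpha$ contains arbitrarily long runs of partial quotients not exceeding $A$.

This holds for almost every $\alpha$ and for every $\alpha$ of bounded type.

**Theorem 1.** *Assume (R) and fix any $\beta$. There is a meagre set $\mathcal E$ of Lebesgue measure zero such that, for $U\notin\mathcal E$, the spectral projection $1_S(H)$ vanishes and every state $\Psi$ satisfies*

$$
\lim_{R\to\infty}\ \sup_{t\in\mathbb R}\|F_Re^{-itH}\Psi\|=0. \tag{2}
$$

*If $\alpha$ is of bounded type, there is $\sigma>0$ such that $\dim_H\mathcal E\le1-\sigma$. In that case, for almost every $U$, a pair starting on one site has $\sup_t\langle|n_1-n_2|^p\rangle_t<\infty$ for $0<p<\sigma/2$.*

**Theorem 2.** *Assume (R) and fix any $\beta$. Replace $U\delta_{n_1,n_2}$ by $U_{n_1}\delta_{n_1,n_2}$, where the $U_n$ are independent with a common bounded density whose support is compact and contains $0$. Then, almost surely, $H$ has a complete set of exponentially decaying eigenfunctions.*

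For example, the $U_n$ may be uniform on $[0,U]$ with $U$ arbitrarily small. Both theorems rest on the following property of the free problem.

**Proposition.** *Under (R), $|S|=0$. For $\alpha$ of bounded type, $|S_\delta|\le C\delta^\sigma$ for some $\sigma>0$ and all $\delta\le1$.*

Becker, Jitomirskaya and Krasovsky [8] cover $\Sigma$ by at most $2q$ intervals of total length $C/q$, where $q$ is a continued-fraction denominator. This is exactly borderline for the sum $\Sigma+\Sigma$. The equality $|S|=0$ was obtained in [9] for frequencies with eventually large partial quotients; see also the discussion in [10]. We prove the Proposition after deriving the theorems from it. Below, $c$ and $C$ are positive constants that may change from line to line.

We first show that the vectors $|n,n\rangle$ generate the whole symmetric sector under $H$, whether or not $U$ depends on the site. The orthogonal complement of the subspace they generate is $H$-invariant, and its elements vanish on the diagonal. Suppose they all vanish for $|n_1-n_2|\le d$. Evaluating $H\Psi$ at $(n+d,n)$, and using symmetry when $d=0$, gives

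$$\Psi_{n+d+1,n}+\Psi_{n+d,n-1}=0 .$$

A square-summable sequence of constant modulus is zero, so they also vanish at distance $d+1$. By induction the complement is trivial.

Next we average over $U$, using the spectral averaging method of [11–13]. Let $\mu_U$ be the spectral measure of $|n,n\rangle$ and let $z=E+i\epsilon$. The Schur complement formula gives $P(H-z)^{-1}P=(\Lambda+U)^{-1}$, where $\Lambda$ is bounded, independent of $U$, and $\operatorname{Im}\Lambda\le-\epsilon$. As a function of $U$, a diagonal element of this inverse is analytic with positive imaginary part for $\operatorname{Im}U<\epsilon$, and behaves as $1/U$ at infinity. By the Herglotz theorem,

$$
\operatorname{Im}\int\frac{d\mu_U(E')}{E'-z}=\int\frac{\epsilon\,d\varpi(v)}{(U-v)^2+\epsilon^2},
$$

with a probability measure $\varpi$ independent of $U$. Hence any measure $\rho$ with $\rho(I)\le|I|^s$ on intervals, $0<s\le1$, satisfies

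$$
\int\mu_U([E-\epsilon,E+\epsilon])\,d\rho(U)\le C\epsilon^s. \tag{3}
$$

Let $\mathcal E$ be the set of $U$ for which $\mu_U(S)>0$ for some $n$. Taking Lebesgue measure in (3) and using $|S|=0$ gives $|\mathcal E|=0$. Since $\mu_U(S)$ is upper semicontinuous in $U$, the set $\mathcal E$ is a countable union of closed null sets, hence meagre. Outside $\mathcal E$, the generating property gives $1_S(H)=0$.

For bounded type, $S$ is covered by $C\epsilon^{\sigma-1}$ intervals of length $\epsilon$. Thus (3) gives $\int\mu_U(S)\,d\rho=0$ whenever $s>1-\sigma$, and Frostman's lemma yields $\dim_H\mathcal E\le1-\sigma$.

It remains to show that energies away from $S$ describe bound pairs. Put $\Pi=1-1_{S_\delta}(H)$ with $\delta\le1$, so that $H_0\Pi-\Pi H=-UP\Pi$. Choose $k\in L^1$, decaying faster than any power, with $\int k(s)e^{is\xi}ds=1/\xi$ for $|\xi|\ge1$. The standard solution of this Sylvester equation [14] is

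$$
\Pi=-U\int k(\delta s)\,e^{isH_0}P\,\Pi\,e^{-isH}\,ds .
$$

Conjugation by $\exp\min(|n_1-n_2|,R)$ changes $H_0$ by at most $4(e-1)<7$ in norm. Therefore $\|F_Re^{isH_0}P\|\le\min(1,e^{7|s|-R})$. Splitting the integral at $|s|=R/14$, we obtain, for every $m$ and $R\ge1$,

$$
\sup_t\|F_Re^{-itH}\Psi\|\le\|1_{S_\delta}(H)\Psi\|+C_m|U|\,\delta^{-1}(\delta R)^{-m}\|\Psi\|. \tag{4}
$$

Letting $R\to\infty$ and then $\delta\to0$ proves (2).

For bounded type and $\Psi=|n,n\rangle$, take $\delta=R^{-1/2}$. By (3), the square of the left side of (4) has integral $O(R^{-\sigma/2})$ over any bounded range of $U$. Summing against $R^{p-1}$ gives the moment bound. This proves Theorem 1.

We now prove Theorem 2. Stretches of weak interaction act as barriers, an idea going back to [15], and we combine this with the fractional moments of [16].

Fix $E\notin S$ and $z=E+i\epsilon$ with $0<\epsilon\le1$. Choose $\delta<\frac12\operatorname{dist}(E,S)$ so that $p=\mathbb P(|U_n|\le\delta)$ lies in $(0,1)$. Divide $\mathbb Z$ into cells of length $m$, and call a cell a barrier if $|U_n|\le\delta$ throughout it. Condition on the set $\{n:|U_n|\le\delta\}$ and on the values of $U_n$ in the barriers. The remaining couplings are independent, with densities bounded independently of $m$. Their sites form finite clusters separated by barriers.

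Let $G_1$ be the resolvent at $z$ with only the barrier couplings present. The Combes–Thomas estimate bounds its kernel by $Ce^{-c\,\mathrm{dist}}$, uniformly in $m$, $\epsilon$ and the conditioning. Write $K_{jl}=\langle j,j|G_1|l,l\rangle$. Switching on the couplings in a finite union $\mathcal C$ of clusters gives the resolvent

$$
G=G_1-G_1\Theta^{\mathcal C}G_1,\qquad \Theta^{\mathcal C}=(U^{-1}+K)^{-1}=U-UGU\quad\text{on }\ell^2(\mathcal C).
$$

The two-site estimate of [16] bounds the average of $|\langle j,j|G|l,l\rangle|^{1/2}$ over $U_j,U_l$ in terms of their supports and density bounds only. So the same average of $|\Theta^{\mathcal C}_{jl}|^{1/2}$ is at most a constant $C_*$ independent of $m$.

If $j$ lies in a cluster $\mathcal D$ and $l\in\mathcal C\setminus\mathcal D$, block inversion gives

$$
\Theta^{\mathcal C}_{jl}=-\sum_{j'\in\mathcal D}\ \sum_{l'\in\mathcal C\setminus\mathcal D}\Theta^{\mathcal C}_{jj'}\,K_{j'l'}\,\Theta^{\mathcal C\setminus\mathcal D}_{l'l}.
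$$

The last factor does not depend on the couplings in $\mathcal D$. Let $d(j,l)\le|j-l|/m$ count the barriers between $j$ and $l$. For large $m$,

$$
C_*\sum_{j',l'}|K_{j'l'}|^{1/2}e^{d(j',l')}\le C\sum_{r\ge m}r\,e^{-(c/2-1/m)r}\le1 .
$$

Induction on the number of clusters now bounds the conditional expectation of $|\Theta^{\mathcal C}_{jl}|^{1/2}$ by $C_*e^{-d(j,l)}$.

Cells are barriers independently, with probability $p^m>0$, so $\mathbb E\,e^{-d(j,l)}\le Ce^{-c|j-l|}$. Letting $\mathcal C$ exhaust the clusters gives

$$
\mathbb E\,|\langle n_1,n_2|(H-z)^{-1}|n,n\rangle|^{1/2}\le Ce^{-c(|n_1-n|+|n_2-n|)},
$$

uniformly in $\epsilon$. Since $|S|=0$, this holds for almost every $E$, with constants depending on $E$.

Thus, for almost every $E$, almost surely, $(H-E-i\epsilon)^{-1}|n,n\rangle$ stays bounded in norm as $\epsilon\downarrow0$ and has an exponentially decaying limit. This is the Simon–Wolff criterion [11]. It implies that the cyclic subspace of $|n,n\rangle$ is almost surely spanned by exponentially decaying eigenfunctions. These subspaces generate the symmetric sector, which proves Theorem 2.

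We turn to the Proposition. Let $N$ be the one-particle density of states and put

$$
L(z)=\int\log|E-z|\,dN(E),\qquad \nu(z)=y\,\partial_yL=\int\frac{y^2\,dN(E)}{(E-x)^2+y^2},
$$

where $z=x+iy$ and $y>0$ in the second formula. The Lyapunov exponent $L$ is continuous and vanishes on $\Sigma$ [17]. It is positive and harmonic elsewhere, so Harnack's inequality gives $\nu\le L$.

Let $q,q'$ denote denominators of convergents of $\alpha$, including $1$, and put $\theta_n=\theta+\pi n\alpha$. Any $q$ consecutive points $\theta_n$ on $\mathbb R/\pi\mathbb Z$ are more than $\pi/(2q)$ apart and meet every closed arc of length $2\pi/q$.

Following [8], we use the chiral gauge. Let $J_\theta$ be the Jacobi matrix with zero diagonal and hopping $b_n=2\sin\theta_n$ between $n$ and $n+1$. Let $T$ be the shift $(T\phi)(n)=\phi(n+1)$, and put $u=-ie^{i\theta_n}T$, $v=ie^{-i\theta_n}T$. Then

$$J_\theta=u+u^*+v+v^*,\qquad uv=e^{-2\pi i\alpha}vu.$$

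The irrational rotation algebra is simple and has a unique trace, so $J_\theta$ has spectrum $\Sigma$ and density of states $N$. We work with the Cayley transform

$$
V_\theta=(J_\theta-\bar z)(J_\theta-z)^{-1}=1+2iy(J_\theta-z)^{-1},
$$

which is a symmetric matrix and is unitary for real $\theta$.

Let $\psi_\theta=(J_\theta^+-z)^{-1}\delta_1$, where $J^+_\theta$ is the restriction to $n\ge1$. For $n>R$ we have $\psi_\theta(n)=-b_R\psi_\theta(R)\psi_{\theta_R}(n-R)$. Hence

$$
\frac{\|1_{>R}\psi_\theta\|}{\|\psi_\theta\|}=\exp\Big(-\sum_{j=0}^{R-1}f(\theta_j)\Big),\qquad e^{-f(\theta)}=|b_1\psi_\theta(1)|\frac{\|\psi_{\theta_1}\|}{\|\psi_\theta\|}\le1. \tag{5}
$$

By the Thouless formula, $f$ has mean $L(z)$. The block $1_{\le0}V_\theta1_{>0}$ has norm at most one, and its rows are proportional to $\psi_\theta$. Therefore

$$D_R(\theta):=\|1_{\le0}V_\theta1_{>R}\|$$

is bounded by the quantity (5). Unique ergodicity, applied to continuous truncations of $f$, shows that $D_R$ decays uniformly in $\theta$ at every rate below $L(z)$.

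Now we use Aubry duality. Let $X$ be the position operator. The shift $\theta\to\theta+ig$ multiplies $(u,v)$ by $(e^{-g},e^g)$, while conjugation by $e^{gX}$ multiplies them by $(e^{-g},e^{-g})$. In both cases the adjoints receive the inverse factors. The automorphism $u\to v$, $v\to u^*$ carries the first deformation of $J_\theta$ to the second. Consequently $V_\theta$ is holomorphic for $|\operatorname{Im}\theta|<L(z)$, and

$$
\|V_{\theta+ig}\|=\|e^{gX}V_\theta e^{-gX}\|<\infty,\qquad |g|<L(z), \tag{6}
$$

with both sides independent of real $\theta$. In the next three lemmas all constants are absolute.

**Lemma 1.** *There is $C_0>1$ such that $L(z)\ge C_0/q$ implies, for real $\theta$,*

$$
\|\partial_\theta V_\theta\|+\|[X,V_\theta]\|\le Cq,\qquad D_0(\theta)\le Cq|\theta|,\qquad D_R(\theta)\le Ce^{-2R/q}.
$$

*Proof.* Let $\Omega<\infty$ be the supremum of (6) over $|g|\le1/q$. For $k\ge1$, the function $w=\log D_{kq}$ is subharmonic and at most $\log\Omega$ in the strip $|\operatorname{Im}\theta|\le1/q$. It is nonpositive on the real axis.

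Let $W$ be the interval of length $2\pi/q$ centred at a real point $\theta_*$. Any $q$ consecutive translates of $W$ by multiples of $\pi\alpha$ cover the circle, so (5) gives $\int_Ww\le-\pi kL$.

Bound $w(\theta_*)$ by its mean over the circle of radius $1/(2q)$, and bound $w$ there by its Poisson integral in the upper or lower half of the strip. The outer boundary has harmonic measure at most $1/2$. On the part of the circle with $|\operatorname{Im}\theta|\ge1/(4q)$, the Poisson kernel is at least $cq$ on $W$. Thus

$$
D_{kq}(\theta_*)\le\Omega^{1/2}e^{-ckqL}\le\Omega^{1/2}e^{-2k}
$$

if $C_0$ is large.

Decompose $V$ into blocks of size $q$. The $d$-th block diagonal has norm at most $1$, and at most $\sup D_{(|d|-1)q}$ when $|d|\ge2$. Conjugation by $e^{gX}$ with $|g|\le1/q$ multiplies this norm by at most $e^{|d|+1}$. Summing gives $\Omega\le C+C\Omega^{1/2}$, hence $\Omega\le C$.

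The bound on $D_R$ follows, and Cauchy's estimate bounds the two derivatives. Finally, $b_0=0$ at $\theta=0$, so $D_0(0)=0$. ∎

**Lemma 2.** *If $L(z)\ge C_0/q$ and $x\in\Sigma$, then $\nu(z)\ge c/q$.*

*Proof.* The positive operator $Q_\theta=(2-V_\theta-V_\theta^*)/4=y^2|J_\theta-z|^{-2}$ has norm one. The mean of $Q_\theta(0,0)$ is $\nu(z)$.

Truncate $Q_0$ to diagonal blocks of length $R$ and average over the $R$ possible offsets. The result is the Fejér mean of $e^{isX}Q_0e^{-isX}$. By Lemma 1 it is within $1/2$ of $Q_0$ when $R=k_0q$, for a suitable absolute $k_0$. Some block $I$ of length $R$ therefore satisfies $\|1_IQ_01_I\|\ge1/3$.

Lemma 1 then gives $\sum_{j\in I}Q_{\theta_j}(0,0)\ge1/4$ for $|\theta|\le c/q$. Integrate over these $\theta$. Each point of the circle is counted at most $k_0$ times, so $\nu(z)\ge c/q$. ∎

**Lemma 3.** *If $L(z)\ge C_0/q$, then for every $q'$,*

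$$
\big|\{E\in[x-y,x+y]:L(E)<1/(4q')\}\big|\le Cy\,q/q'.
$$

*Proof.* We may assume that $q'/q$ is large. Take $\theta$ with all $b_n\ne0$. Let $0\le n_1<n_2<\cdots$ be the sites with $\theta_n\in W=[-1/(2q'),1/(2q')]$ modulo $\pi$. They are at least $q'$ apart and have density $1/(\pi q')$. Put $P_k=1_{>n_k}$. By Lemma 1, with $\eta=Cq/q'\le1/8$,

$$
\|P_kV1_{\le n_{i+1}}\|\le\eta^{k-i},\qquad 0\le i<k. \tag{7}
$$

Here the case $k=i+1$ uses the bound on $D_0$. The others use the bound on $D_R$ with $R\ge(k-i-1)q'$.

For $j>l$ we have $V(j,l)=\chi_+(j)\chi_-(l)$, where $\chi_\pm$ are Weyl solutions. Let $g_k$ be the normalized restriction of $\chi_+$ to $n>n_k$. Let $e_k$ be the normalized restriction of $\chi_-$ to $n_k<n\le n_{k+1}$.

For $\operatorname{Im}\zeta>0$, $\zeta\ne z$, put $\omega=(\zeta-\bar z)/(\zeta-z)$, so that $|\omega|>1$. Define

$$
\phi=(V-\omega)^{-1}\delta_0=(1-\omega)^{-1}\big[1+(\zeta-z)(J-\zeta)^{-1}\big]\delta_0 .
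$$

On $n\ge1$ this is a nonzero multiple of the Weyl solution at $\zeta$. By (5), $n_k^{-1}\log\|P_k\phi\|\to-L(\zeta)$ for almost every $\theta$.

Write $P_kV(1-P_k)\phi=o_kg_k$. The equation $P_k(V-\omega)\phi=0$ gives $P_k\phi=o_k(\omega-P_kVP_k)^{-1}g_k$. Put

$$
h_k=\sum_le_k(l)\,\big[(\omega-P_kVP_k)^{-1}g_k\big](l).
$$

Its modulus depends on $\theta$ and $k$ only through $\theta_{n_k}$. Splitting $(1-P_k)\phi$ at the sites $n_i$ and using (7) yields

$$
|o_k|\le v_k:=\eta^k\|\phi\|+\sum_{1\le i<k}\eta^{k-i}|h_i||o_i| .
$$

It follows that $v_{k+1}\le\eta(1+|h_k|)v_k\le\frac14\max(1,8\eta|h_k|)\,v_k$. The ergodic theorem now gives

$$
\pi q'L(\zeta)\ge\log4-\big\langle\log_+(8\eta|h|)\big\rangle_W , \tag{8}
$$

where the brackets denote the mean over $W$.

The operator $P_kVP_k$ is a contraction. By unitary dilation, $h$ is the Cauchy transform in $\omega$ of a measure of total variation at most one on the unit circle. Kolmogorov's inequality bounds the angular measure of $\{|h|>\lambda\}$ by $C/\lambda$ on every circle $|\omega|=r>1$. Hence $\int\log_+(8\eta|h|)\,d\arg\omega\le C\eta$.

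The mean in (8) is therefore at most $1/2$ outside a set of angles of measure $C\eta$. Off that set, $L(\zeta)>1/(4q')$. Let $r\downarrow1$, and use the continuity of $L$ and $|dE/d\arg\omega|\le y$ on $[x-y,x+y]$. ∎

Now fix a long run of partial quotients bounded by $A$. Constants may henceforth depend on $A$, but not on the run. Consecutive denominators in the run have ratio at most $A+1$. So Lemmas 2 and 3 give a range of levels $[\ell_-,\ell_+]$, with $\ell_+/\ell_-$ growing exponentially in the length of the run, in which

$$
\nu(z)\ge cL(z)\quad(x\in\Sigma),\qquad \big|\{L<\ell'\}\cap[x-y,x+y]\big|\le Cy\,\frac{\ell'}{L(z)}. \tag{9}
$$

Here $L(z)$ and $\ell'$ lie in the range. We shrink the range by a fixed factor at both ends, so that levels may be changed by bounded factors below. Lemma 3 with $q=1$ and $z=iy_0$, for a large absolute $y_0$, also gives $|\{L<\ell\}|\le C\ell$ on the real line.

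Let $\mathcal I_\ell$ be the family of components of $\{E\in\mathbb R:L(E)<\ell\}$. Each component meets $\Sigma$, because $L$ is concave off $\Sigma$ and tends to infinity. For $x\in\Sigma$, define $y(x,\ell)$ by $L(x+iy(x,\ell))=\ell$. Since $cL\le\nu\le L$, this height changes by a bounded factor when $\ell$ does.

Let $I\in\mathcal I_\ell$, $x\in I\cap\Sigma$ and $y=y(x,\ell)$. We claim that

$$
[x-cy,x+cy]\subset I\subset[x-Cy,x+Cy],\qquad |I\cap\{L<\ell'\}|\le C|I|\frac{\ell'}{\ell},\qquad c\ell\le N(I)\le C\ell. \tag{10}
$$

The first inclusion follows from Harnack's inequality, since $L(E)\le L(E+iy')\le CL(x+iy')$ for $|E-x|\le y'$.

For the second, apply (9) at the height $Y=y(x,M\ell)$, with $M$ a large constant. It gives $|I\cap[x-Y,x+Y]|<Y$, so $I\subset[x-Y,x+Y]$. The same application of (9) gives the length bound, and $N(I)\le2\nu(x+iY)\le C\ell$.

For the lower bound on $N(I)$, put $y'=y(x,\ell/M')$. The bounds just proved give $y'\le Cy/M'$. We have $\nu(x+iy')\ge c\ell/M'$, while energies outside $I$ contribute at most $C(y'/y)^2\nu(x+iy)\le C\ell/M'^2$. A large constant $M'$ completes the proof of (10).

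In particular, $\mathcal I_\ell$ has at most $C/\ell$ members, of total length at most $C\ell$. Consequently

$$
\sum_{I\in\mathcal I_\ell}|I|^{1/2}\le C,\qquad |B+\Sigma|\le C(|B|/\ell+\ell)\quad\text{for every interval }B. \tag{11}
$$

These are the borderline estimates. The gain comes from gap edges, by a mechanism like the one Tolsa used for harmonic measure on regular sets [18]. We show that, for some $\gamma>0$, every $I\in\mathcal I_\ell$ contains an $I'\in\mathcal I_{\varepsilon\ell}$ with

$$
|I'|\le C\varepsilon^{2+\gamma}|I|, \tag{12}
$$

whenever $\varepsilon<1$ and $\varepsilon\ell$ lies in the range.

Let $E_*=\min(I\cap\Sigma)$. By (10), $(E_*-r_0,E_*)$ misses $\Sigma$, where $r_0=c\,y(E_*,\ell)$. For $r\le r_0$, let $\kappa(r)$ be the largest constant such that $L(\zeta)\ge\kappa(r)\operatorname{Re}\sqrt{E_*-\zeta}$ on the disc $|\zeta-E_*|\le r$. The difference of the two sides is nonnegative and harmonic in this disc slit along $[E_*,E_*+r]$, and it equals $L$ on the slit.

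By (9), $L\ge cL(E_*+ir)$ on at least half of $[E_*+r/4,E_*+r/2]$. The map $\sqrt{E_*-\zeta}$ takes the slit disc to a half-disc, where the Poisson formula gives

$$
\kappa(r/8)\ge\kappa(r)+c\,r^{-1/2}L(E_*+ir).
$$

Also $L(E_*+ir)\ge\kappa(r)\sqrt{r/2}$. Thus $\kappa(r_0/8)\ge c\ell r_0^{-1/2}$, and each further step multiplies $\kappa$ by at least $1+c$. It follows that $L(E_*+ir)\ge c\ell(r/r_0)^{1/(2+\gamma)}$ for some $\gamma>0$, as long as the levels remain in the range. By (10), the component of $\mathcal I_{\varepsilon\ell}$ containing $E_*$ satisfies (12).

A martingale argument turns this one short component into a gain for the whole sum. Fix $I\in\mathcal I_\ell$ and put $\ell_j=\varepsilon^j\ell$ for $0\le j\le K$. Choose a point of $I$ with law $N/N(I)$, and let $I_j\in\mathcal I_{\ell_j}$ be the component containing it. Define

$$
Y_j=\frac{|I_j|}{\ell_j^2},\qquad Z_j=\frac{|I_j\cap\{L<\ell_K\}|}{\ell_K\,N(I_j)} .
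$$

Then $Z_j$ is a martingale. By (10), $Z_j\le CY_j$, $Z_K\ge cY_K$ and $\mathbb EY_j\le CY_0$.

By (10) and (12), $Z_{j+1}\le C_1\varepsilon^\gamma Y_j$ with conditional probability at least $c\varepsilon$. On the event $\mathcal G_j=\{Z_j\ge2C_1\varepsilon^\gamma Y_j\}$, this means a drop by a factor of at least two. Therefore

$$
\mathbb E\sqrt{Z_j}-\mathbb E\sqrt{Z_{j+1}}=\mathbb E\,\frac{(\sqrt{Z_{j+1}}-\sqrt{Z_j})^2}{2\sqrt{Z_j}}\ge c\varepsilon\,\mathbb E\big[\sqrt{Z_j};\mathcal G_j\big].
$$

The left sides sum to at most $C\sqrt{Y_0}$, so one of them is at most $C\sqrt{Y_0}/K$. Off $\mathcal G_j$ we have $\sqrt{Z_j}\le C\varepsilon^{\gamma/2}\sqrt{Y_j}$. For that index $j$,

$$
\mathbb E\sqrt{Z_K}\le\mathbb E\sqrt{Z_j}\le C\Big(\frac1{\varepsilon K}+\varepsilon^{\gamma/2}\Big)\sqrt{Y_0}.
$$

Choose $\varepsilon$ small and then $K$ large, and put $\lambda=\varepsilon^K\le1/2$. By (10), the last estimate becomes

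$$
\sum_{I'\in\mathcal I_{\lambda\ell},\ I'\subset I}|I'|^{1/2}\le\tfrac12|I|^{1/2}. \tag{13}
$$

Finally, take $j$ with $\lambda^{2j}\ell_+\ge\ell_-$, and put $\ell=\lambda^j\ell_+$ and $\delta=(\lambda^{2j}\ell_+)^2$. By (11) and (13), $\sum_{I\in\mathcal I_\ell}|I|^{1/2}\le C2^{-j}$. Let $B$ be the $\delta$-neighbourhood of $I\in\mathcal I_\ell$. The second bound in (11), at the level $\min(|B|^{1/2},\ell_+)$, gives

$$|B+\Sigma|\le C\big(|I|^{1/2}+\delta^{1/2}+|I|/\ell_+\big).$$

Summing over $I$, we obtain

$$
|S_\delta|\le C(2^{-j}+\lambda^j).
$$

Under (R), $j$ can be arbitrarily large, so $|S|=0$. For bounded type, a single range $(0,\ell_+]$ serves for all $j$. This gives $|S_\delta|\le C\delta^\sigma$ with $\sigma=\log2/(4\log\lambda^{-1})$, and the Proposition is proved.

In summary, at the critical point the states created by the interaction exhaust the symmetric sector, for almost every $U$ and every flux satisfying (R). The unshifted butterfly of [1] remains part of the spectrum, since the particles can be placed arbitrarily far apart, but it carries no spectral weight. This is compatible with the almost free states seen numerically, because the bound (4) on the pair size grows without limit as the energy approaches $S$. For a random interaction as in Theorem 2, the localization is complete in both coordinates. For constant $U$ we have proved localization of the relative coordinate only, and have not determined the spectral type of the centre-of-mass motion or whether $\mathcal E$ contains any point other than $U=0$.
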